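\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\db}{\bar\partial}
\newcommand{\En}{\mathcal{E}}
\newcommand{\mass}{\mathbf{m}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Tw}{Tw}

\begin{document}
\title{On bounded curvature and a finite dimensional model for coherent sheaves on compact complex manifolds}
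\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a compact complex manifold, not assumed K\"ahler or algebraic. We prove that every object of $D^b_{\mathrm{Coh}}(X)$ is represented by a Hermitian cohesive module whose curvature is bounded by a constant independent of the object. We also prove an analog of Beilinson's theorem: up to direct summands, the whole derived category consists of finite tuples of matrices of norm less than one that satisfy a single finite system of convergent noncommutative equations. The size of the matrices defines a mass, which is comparable to a curvature energy and detects bounded families. On a projective manifold it is comparable to the Harder--Narasimhan mass of Li's stability conditions.
\end{abstract}

\tableofcontents

\section{Introduction}
On projective space, Beilinson's theorem \cite{Bei} turns complexes of coherent sheaves into linear algebra. An object is given by finitely many matrices, and the equations they satisfy do not depend on its rank or Chern classes. Bondal and Van den Bergh \cite{BV} showed that the derived category of every smooth projective variety has a generator, which gives a description of the same kind. For a general compact complex manifold there are two obstructions. Voisin \cite{Voi} found coherent sheaves with no resolution by holomorphic vector bundles, and To\"en and Vaqui\'e \cite{TV} proved that the derived category is saturated only when the manifold is an algebraic space.

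Block's cohesive modules \cite{Blo} remove the first obstruction. Qiang \cite{Qia} constructed their Chern superconnections and Bott--Chern classes, and Bismut, Shen and Wei \cite{BSW} proved the Riemann--Roch--Grothendieck theorem for these classes. A cohesive module is still an infinite dimensional piece of data, and this theory gives no control on its curvature. We show that the curvature can be controlled uniformly, and that a finite description then exists on every compact complex manifold, with convergent power series in place of polynomials. Throughout, $X$ is a compact connected complex manifold of dimension $n\geq1$ with a fixed Hermitian metric, and $D(X)=D^b_{\mathrm{Coh}}(X)$.

In section 2, we bound the curvature. Norms of endomorphisms are always operator norms.

\begin{theorem}\label{T1}
There are constants $C_0,C_1,\dots$, depending only on $X$ and its metric, with the following property. Every object of $D(X)$ is represented by a Hermitian cohesive module whose Chern superconnection has curvature $\mathcal{R}$ satisfying
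\[
|\nabla^m\mathcal{R}|\leq C_m\qquad\text{for all }m\geq0.
\]
\end{theorem}

A line bundle of large degree has no metric of small curvature, so the rank of the representative has to grow. We bound this rank as well.

In section 3, we reduce the infinitely many Fourier coefficients of a superconnection to finitely many. This gives our main result.

\begin{theorem}\label{T2}
There are integers $d_1,\dots,d_N$ and power series $\Phi_1,\dots,\Phi_N$ in $N$ noncommuting variables, with absolutely summable coefficients, such that the following holds. Consider the pairs $(V,a)$, where $V$ is a finite dimensional graded Hilbert space and $a=(a_1,\dots,a_N)$ satisfies
\begin{equation}\label{main}
a_j\in\End^{d_j}V,\qquad \|a_j\|<1,\qquad \Phi_1(a)=\dots=\Phi_N(a)=0.
\end{equation}
They are the objects of an $A_\infty$-category $\Tw(X)$ with morphism spaces $H\otimes\Hom(V,V')$, where $H$ is a fixed graded space of dimension $N$. Its operations are convergent series in the matrices. The cohomology category of $\Tw(X)$ is equivalent to a full triangulated subcategory of $D(X)$ which contains $\sF\oplus\sF[1]$ for every $\sF\in D(X)$. In particular $D(X)$ is its idempotent completion.
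\end{theorem}

Convergent $A_\infty$-models for the small deformations of one object are known; see Fukaya \cite{Fuk} and Toda \cite{Tod}. There the equations and the radius of convergence depend on the object. In Theorem \ref{T2}, one system and one radius serve all objects at once.

In the last section, we study the mass $\mass(\sF)$, the least $\dim V$ for which $\sF$ is a direct summand of the object defined by a solution $(V,a)$ of \eqref{main}. We compare it with the energy
\begin{equation}\label{energy}
\En(E)=\rk E\cdot\int_X\Big(1+|F_\nabla|+\sum_{k\neq1}|\E''_k|^2\Big)^{n+1}
\end{equation}
of a Hermitian cohesive module. Here $\rk E$ is the sum of the ranks in all degrees, and $F_\nabla$ is the curvature of the connection component.

\begin{theorem}\label{T3}
The mass has the following properties.
\begin{enumerate}
\item It is invariant under shifts and does not increase on passing to a direct summand. If $\sF'\to\sF\to\sF''$ is an exact triangle, then $\mass(\sF)\leq\mass(\sF')+\mass(\sF'')$.
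\item $\sum_i\dim\Hom(\sF,\sG[i])\leq N\,\mass(\sF)\,\mass(\sG)$.
\item $C^{-1}\mass(\sF)\leq\inf_E\En(E)\leq C\,\mass(\sF)$, where $E$ runs over the Hermitian cohesive modules having $\sF$ as a direct summand in $D(X)$, and $C$ is independent of $\sF$.
\item Let $Y$ be a second compact connected complex manifold of positive dimension. For $\sK\in D(Y\times X)$, the Fourier--Mukai transform satisfies $\mass(\mathsf{FM}_{\sK}\sF)\leq C\,\mass(\sK)\,\mass(\sF)$, with $C$ independent of $\sK$ and $\sF$.
\item A set of objects is bounded (Definition \ref{bdd}) if and only if their masses and the degrees of their cohomology sheaves are bounded.
\end{enumerate}
\end{theorem}

Li \cite{Li} constructed Bridgeland stability conditions on all projective manifolds. Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP} ask for a theory of metrized objects whose mass refines the Harder--Narasimhan mass $m_\sigma$. Kryczka, Sheshmani and Yau \cite[Prop.~8.4]{KSY} showed that a natural trace norm on Hermitian cohesive modules does not bound $m_\sigma$. The energy \eqref{energy} does, and it is optimal up to a constant.

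\begin{theorem}\label{T4}
Let $X$ be projective, and let $\sigma$ be a stability condition with a mass--Hom bound, for instance one of Li's. There is a constant $C_\sigma$ such that for all $\sF\in D(X)$,
\[
C_\sigma^{-1}m_\sigma(\sF)\leq\inf_E\En(E)\leq C_\sigma m_\sigma(\sF),
\]
the infimum being taken as in Theorem \ref{T3}.
\end{theorem}

We fall short of the goal that motivated this work, which is to construct stability conditions on all compact K\"ahler manifolds. Theorem \ref{T3} provides a mass there, but no Harder--Narasimhan filtrations. Our constants are not explicit, and Theorems \ref{T2}--\ref{T4} allow direct summands.

The proofs combine known tools. Transforming by a resolution of the diagonal is Beilinson's idea, spectral truncations of superconnections are used in \cite{BSW}, and the gauge fixing is Kuranishi's. The new point is that the spectral cutoffs can be chosen independently of the object and of its rank.

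\section{Hermitian cohesive modules of bounded curvature}
\subsection{Cohesive modules and their energy}
Write $\A=\A^{0,\bullet}(X)$. Tensor products and commutators follow the Koszul sign rule. A cohesive module $E=(E^\bullet,\E'')$ is a smooth graded vector bundle of finite total rank with a $\db$-superconnection $\E''=\sum_k\E''_k$ of degree one and square zero. Here $\E''_1$ is a $\db$-connection, and $\E''_k\in\A^{0,k}(X,\End^{1-k}E)$ for $k\ne1$.

We use the following facts from \cite{Blo,BSW}. Sending $E$ to its sheaf of $(0,\bullet)$-forms is an equivalence from the homotopy category of cohesive modules to $D(X)$. Pull-backs and tensor products of cohesive modules compute the corresponding derived functors.

A Hermitian cohesive module has in addition a metric on each $E^d$. Let $\nabla$ be the unitary connection with $(0,1)$-part $\E''_1$. The Chern superconnection of \cite[\S2.2]{Qia} and its curvature are
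\begin{equation}\label{chern}
\E=\nabla+\sum_{k\neq1}\big(\E''_k+(\E''_k)^*\big),\qquad\mathcal{R}=\E^2.
\end{equation}

\begin{definition}
Let $V$ be a finite dimensional graded Hilbert space. An element $\alpha\in\A\otimes\End V$ of total degree one is \emph{flat} if $\db\alpha+\alpha^2=0$. In this case $M(V,\alpha)$ denotes the Hermitian cohesive module given by the trivial bundle with fiber $V$ and the superconnection $\db+\alpha$.
\end{definition}

The norms $\|\alpha\|_{C^m}$ are computed in a fixed finite atlas, using the operator norm on $\End V$. The connection of $M(V,\alpha)$ is $d+\alpha_1-\alpha_1^*$, where $\alpha_1$ is the $(0,1)$-part of $\alpha$ and $\alpha_1^*$ is its usual conjugate transpose. Hence
\begin{equation}\label{triv}
\|\alpha\|_{C^1}\leq c\quad\Longrightarrow\quad\En(M(V,\alpha))\leq C(c)\dim V.
\end{equation}

For a Hermitian cohesive module $E$, let $\E''^{\dagger}$ be the $L^2$-adjoint of $\E''$ on $\A^{0,\bullet}(X,E)$. The Laplacian $\Box_E=[\E'',\E''^\dagger]$ is elliptic, preserves the total degree and commutes with $\E''$. Let $N_E(\lambda)$ be the number of its eigenvalues that are at most $\lambda^2$, counted with multiplicity.

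\begin{lemma}\label{count}
For each $\lambda$ there is a constant $C_\lambda$ such that $N_E(\lambda)\leq C_\lambda\En(E)$ for all $E$.
\end{lemma}
\begin{proof}
Let $\widetilde\nabla$ be the tensor product connection on $\Lambda^{0,\bullet}T^*X\otimes E$, and put $T=\widetilde\nabla^*\widetilde\nabla+1$. The operator $\sqrt2(\E''+\E''^\dagger)$ differs from the spin$^c$ Dirac operator twisted by $(E,\nabla)$ by an endomorphism of norm at most $C(1+\sum_{k\ne1}|\E''_k|)$. So the Lichnerowicz formula shows that every $s$ in the span of the eigenvectors counted by $N_E(\lambda)$ satisfies
\[
\langle Ts,s\rangle\leq\int_Xw|s|^2,\qquad w=C'_\lambda\Big(1+|F_\nabla|+\sum_{k\neq1}|\E''_k|^2\Big).
\]
By the min-max principle, $T^{-1/2}wT^{-1/2}$ has at least $N_E(\lambda)$ eigenvalues $\geq1$. With $p=n+1$, the Lieb--Thirring trace inequality \cite{Ara} gives
\[
N_E(\lambda)\leq\Tr\big(T^{-1/2}wT^{-1/2}\big)^p\leq\Tr\big(T^{-p/2}w^pT^{-p/2}\big)=\int_Xw^p\operatorname{tr}T^{-p}(x,x).
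\]
The heat kernel of $\widetilde\nabla^*\widetilde\nabla$ is dominated in operator norm by the scalar heat kernel \cite{HSU}, so on the diagonal its norm is at most $C(1+t^{-n})$. Integrating against $t^{p-1}e^{-t}\,dt$ and using $p>n$, we obtain $\operatorname{tr}T^{-p}(x,x)\leq C\rk E$.
\end{proof}

We will use the homological perturbation lemma three times, in the following form \cite{Cra}.

\begin{lemma}\label{HPL}
Let $(\mathcal C,d)$ be a complex and $Q$ an operator of degree $-1$ such that $P=1-[d,Q]$ is a projection and $Q^2=PQ=QP=0$. Suppose that $\delta$ has degree one, $(d+\delta)^2=0$, and $1+Q\delta$ is invertible. Then $d+P\delta(1+Q\delta)^{-1}$ is a differential on $P\mathcal C$. The maps
\[
i=(1+Q\delta)^{-1}|_{P\mathcal C},\qquad p=P(1+\delta Q)^{-1}
\]
are inverse homotopy equivalences between this complex and $(\mathcal C,d+\delta)$, and $pi=1$.
\end{lemma}

\subsection{A uniform model for direct images}
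For $\sK\in D(Y\times X)$ we write $\mathsf{FM}_{\sK}\sF=Rp_{Y*}(\sK\otimes^Lp_X^*\sF)$.

\begin{proposition}\label{image}
Let $Y$ be a compact complex manifold and $K=M(U,\kappa)$ a cohesive module on $Y\times X$ with $\|\kappa\|_{C^m}\leq b_m$ for all $m$. There are a number $\lambda$ depending only on $b_0$, and numbers $c_m$ depending only on $b_0,\dots,b_m$, with the following property. For every Hermitian cohesive module $E$ on $X$,
\[
\mathsf{FM}_KE\cong M(V,\alpha),\qquad V=U\otimes E_\lambda,\qquad\|\alpha\|_{C^m}\leq c_m,
\]
where $E_\lambda$ is the sum of the eigenspaces of $\Box_E$ with eigenvalue at most $\lambda^2$.
\end{proposition}

The numbers also depend on the manifolds and their metrics, but not on $U$ or $E$.

\begin{proof}
Put $\mathcal B=U\otimes\A^{0,\bullet}(X,E)$. Dolbeault complexes consist of fine sheaves. So $\mathsf{FM}_KE$ is represented by the sheaf $\mathcal C$ of smooth $(0,\bullet)$-forms on $Y$ with values in $\mathcal B$, with differential $\db_Y+\E''+\kappa$.

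At $y\in Y$, the operator $\kappa(y)$ acts on $\Lambda^{0,\bullet}T_y^*Y\otimes\mathcal B$ by endomorphisms of $U$ and multiplication by forms. It acts as the identity on $E$. Its $L^2$ operator norm is therefore at most $Cb_0$, and its derivatives of order $m$ in $y$ have norm at most $C(m)b_m$. These bounds do not involve $E$. Choose $\lambda=2Cb_0+1$.

Let $P$ be the orthogonal projection of $\mathcal B$ onto $V=U\otimes E_\lambda$, and put $Q=\E''^\dagger\Box_E^{-1}(1-P)$. Then $\|Q\|\leq\lambda^{-1}$ on $L^2$, so $Q\kappa$ and $\kappa Q$ have norm at most $1/2$. Since $P$ and $Q$ are constant in $y$, they satisfy the hypotheses of Lemma \ref{HPL} for $d=\db_Y+\E''$.

The operator $1+Q\kappa(y)$ is invertible on $L^2$. As $Q$ is pseudodifferential of order $-1$, a solution $u$ of $u+Q\kappa(y)u=f$ has the Sobolev regularity of $f$. Thus $1+Q\kappa(y)$ is invertible on each Sobolev space of nonnegative order, and its inverse depends smoothly on $y$. Hence $1+Q\kappa$ is invertible on $\mathcal C$.

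Lemma \ref{HPL} now gives a homotopy equivalence, linear over the forms on $Y$, between $\mathcal C$ and $M(V,\alpha)$, where
\[
\alpha=\E''|_V+P\kappa(1+Q\kappa)^{-1}|_V.
\]
The first term is constant in $y$ and has norm at most $\lambda$. The derivatives of the second are bounded by the Leibniz rule, because $\|(1+Q\kappa)^{-1}\|\leq2$.
\end{proof}

\begin{remark}\label{ip}
The equivalences $i$ and $p$ in this proof have $L^2$ operator norm at most $2$ at every point of $Y$.
\end{remark}

\subsection{Kernels for the diagonal}
Let $B$ be a smooth graded bundle with a $\db$-connection $\nabla''$, not necessarily flat. On $B\oplus B[1]$ consider
\[
\mathbb D=\begin{pmatrix}\nabla''&1\\-(\nabla'')^2&-\nabla''\end{pmatrix},\qquad\eta=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
Then $\mathbb D^2=0$ and $[\mathbb D,\eta]=1$. We denote this contractible cohesive module by $Z(B)$.

Fix a cohesive module $K_\Delta$ on $X\times X$ that represents $\mathcal O_\Delta$. Let $F$ be its underlying graded bundle, and choose $\ell\ge0$ such that $F$ is concentrated in degrees $[-\ell,\ell]$. Choose a graded bundle $F'$ in the same degrees, a trivialization of $F\oplus F'$ with fiber $U_0$, and $\db$-connections on $F$ and $F'$. For $k\geq0$ put
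\begin{equation}\label{Kk}
K^{(k)}=K_\Delta\oplus Z(F')\oplus Z(F)[1]\oplus Z(F')[2]\oplus\dots\oplus Z(F')[2k]\oplus K_\Delta[2k+1].
\end{equation}
This module represents $\mathcal O_\Delta\oplus\mathcal O_\Delta[2k+1]$. Its underlying bundle is $\bigoplus_{j=0}^{2k+1}(F\oplus F')[j]$, so $K^{(k)}=M(U^{(k)},\kappa^{(k)})$ with $U^{(k)}=\bigoplus_jU_0[j]$.

The matrix $\kappa^{(k)}$ is block tridiagonal with respect to $j$, and its blocks belong to a finite list independent of $k$. So each norm $\|\kappa^{(k)}\|_{C^m}$ is bounded independently of $k$. We fix $\lambda$ and $c_m$ as in Proposition \ref{image} for all these kernels at once. Taking $k=0$ and using Lemma \ref{count} gives the following.

\begin{corollary}\label{models}
There are constants $C$ and $c_m$ such that for every Hermitian cohesive module $E$,
\[
E\oplus E[1]\cong M(V,\alpha),\qquad\dim V\leq C\,\En(E),\qquad\|\alpha\|_{C^m}\leq c_m\ \text{ for all }m.
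\]
\end{corollary}

\begin{remark}
The analogous statement for the de Rham complex is false. If $d+\alpha$ is a flat superconnection on a circle and $|\alpha|\leq c$, then the eigenvalues of the monodromy on its cohomology bundles are bounded in terms of $c$. A local system with larger monodromy is not a direct summand.
\end{remark}

\subsection{Removing the shifted summand}
The next proposition implies Theorem \ref{T1}, since every object has a Hermitian cohesive representative.

\begin{proposition}
Let $E$ be a Hermitian cohesive module concentrated in degrees $[b',b'+b]$. It is homotopy equivalent to a Hermitian cohesive module of rank at most $C(1+b)\En(E)$ with $|\nabla^m\mathcal R|\leq C_m$ for all $m$. The constants $C$ and $C_m$ do not depend on $E$.
\end{proposition}
\begin{proof}
We may assume $b'=0$. Put $d_2=-\ell-1$ and $d_1=d_2-n-1$, and choose $k$ with $\ell+b+n-2k-1<d_1$. Proposition \ref{image} for $K^{(k)}$ gives $M(V,\alpha)\cong E\oplus E[2k+1]$. Write $\alpha_q$ for the component of $\alpha$ of form degree $q$. In this proof, \emph{bounded} means bounded in terms of $X$ alone.

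We first show that $\alpha_0$ is uniformly exact in degrees $[d_1,d_2]$. Let $e$ be the projection of $K^{(k)}$ onto the two outer summands of \eqref{Kk}, and let $\eta$ be the sum of the contractions of the other summands. The commutator of $\eta$ with the differential is $1-e$. Hence
\[
[\db+\alpha,\,p\eta i]=1-pei.
\]
The image of $e$ in $\mathcal B$ lies in degrees $\geq-\ell$ and degrees $\leq\ell+b+n-2k-1$. So the component of $pei$ of form degree zero vanishes on $V^d$ for $d_1\leq d\leq d_2$. Let $\eta_0$ be the component of $p\eta i$ of form degree zero; it is bounded by Remark \ref{ip}. For $v\in V^d$ with $d$ in this range, at every point of $X$ we have
\[
|v|^2=\langle\eta_0v,\alpha_0^*v\rangle+\langle\alpha_0v,\eta_0^*v\rangle\leq C|v|\big(|\alpha_0^*v|+|\alpha_0v|\big).
\]
Thus $\Delta=[\alpha_0,\alpha_0^*]$ has a bounded inverse in these degrees. All derivatives of $\Delta^{-1}$ are then bounded as well.

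Define a bundle map $Q_0$ by $Q_0=\alpha_0^*\Delta^{-1}$ in degrees $d_1<d\leq d_2$ and $Q_0=0$ in the other degrees. Then $P_0=1-[\alpha_0,Q_0]$ is an orthogonal projection. It vanishes in degrees $d_1<d<d_2$, and $Q_0^2=P_0Q_0=Q_0P_0=0$.

Apply Lemma \ref{HPL} with $d=\alpha_0$ and $\delta=\db+\sum_{q\geq1}\alpha_q$. Since $\delta$ raises the form degree, $Q_0\delta$ is nilpotent. We obtain the differential
\[
\alpha_0+P_0\delta P_0+\sum_{j=1}^{n}(-1)^jP_0\delta(Q_0\delta)^jP_0
\]
on forms with values in the bundle $P_0V$. In the last sum, every $\db$ stands between two factors whose product is zero. It may therefore be replaced by the derivative of the factor on its right. So this sum is $\A$-linear, has form degree at least two, and is bounded with all its derivatives. For the same reason, the equivalence $i$ of the lemma is $\A$-linear.

We have obtained a cohesive module $E'\cong M(V,\alpha)$ on $P_0V$. For the induced metric its connection is $P_0(d+\alpha_1-\alpha_1^*)P_0$. By \eqref{chern}, its curvature is bounded with all covariant derivatives.

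The components of a superconnection change the bundle degree by an amount in $[1-n,1]$, and $d_2-d_1=n+1$. Hence $E'$ is the direct sum of a cohesive module $E'_+$ in degrees $\geq d_2$ and a cohesive module $E'_-$ in degrees $\leq d_1$. The cohomology sheaves of $E'_+$ and $E$ lie in degrees $\geq d_2$, while those of $E'_-$ and $E[2k+1]$ lie in degrees $<d_2$. Truncating the isomorphism $E'\cong E\oplus E[2k+1]$ gives $E'_+\cong E$.

Finally, $E_\lambda$ lies in degrees $[0,b+n]$. The space $U^{(k)}$ lies in degrees $\leq\ell$ and has bounded dimension in each degree. So the part of $V$ in degrees $\geq d_2$ has dimension at most $C(1+b)N_E(\lambda)$, and Lemma \ref{count} gives the bound on the rank.
\end{proof}

\section{A finite dimensional model for the derived category}
\subsection{Norms on matrix valued forms}
Let $e_1,e_2,\dots$ be an orthonormal basis of $\A$ consisting of homogeneous eigenforms of the Dolbeault Laplacian $\Box$, with eigenvalues $\mu_1\leq\mu_2\leq\dots$. Put $w_j=(1+\mu_j)^{1/2}$. By Weyl's law,
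\begin{equation}\label{weyl}
\sum_jw_j^{-2n-1}<\infty.
\end{equation}
For an integer $s>n$, let $W_s$ be the completion of $\A$ in the norm $\gamma_s\|(1+\Box)^{s/2}u\|_{L^2}$. This Sobolev space is an algebra, and we choose the constant $\gamma_s$ so that the norm is submultiplicative.

\begin{definition}
Let $V,V'$ be finite dimensional graded Hilbert spaces. On each $W_s^q\otimes\Hom^d(V,V')$ we use the projective tensor norm
\[
\|f\|_s=\inf\Big\{\sum_i\|u_i\|_{W_s}\|T_i\|\ :\ f=\sum_iu_i\otimes T_i\Big\}.
\]
On $W_s\otimes\Hom(V,V')$ we use the sum of these norms over $q$ and $d$.
\end{definition}

This choice makes all the estimates below independent of $\dim V$.

\begin{lemma}\label{norms}
The norms $\|\cdot\|_s$ are complete and submultiplicative. A homogeneous operator $L$ on $W_s$ satisfies $\|(L\otimes1)f\|_s\leq\|L\|\,\|f\|_s$. If $f=\sum_je_j\otimes f_j$ has a fixed total degree, then
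\begin{equation}\label{coef}
\gamma_s\sup_jw_j^s\|f_j\|\leq\|f\|_s\leq\gamma_s\sum_jw_j^s\|f_j\|.
\end{equation}
Moreover $\|f\|_{C^1}\leq C\|f\|_{n+2}$, and $\|f\|_s\leq C\|f\|_{C^m}$ for even $m\geq s+2n+1$, with $C$ independent of $V$ and $V'$.
\end{lemma}
\begin{proof}
Everything except the last inequality follows from the definition of the projective norm and the Sobolev embedding. For the last, integration by parts gives $w_j^m\|f_j\|\leq C\|f\|_{C^m}$. Now use \eqref{coef} and \eqref{weyl}.
\end{proof}

We now make all our choices. Put $s_0=n+2$ and $s_1=s_0+2n+1$. By Corollary \ref{models} and Lemma \ref{norms}, there is $r>0$ such that every $\alpha$ produced by that corollary satisfies $\|\alpha\|_{s_1}\leq r$. Set
\[
v_j=3r\gamma_{s_1}^{-1}w_j^{-s_1}e_j,\qquad R=\sum_{j=1}^\infty\|v_j\|_{s_0}.
\]
The sum is finite by \eqref{weyl}. Choose $N$ with $\mu_N<\mu_{N+1}$ so large that $\epsilon=\mu_{N+1}^{-1/2}$ satisfies
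\begin{equation}\label{eps}
\epsilon\max(r,R)\leq1/16.
\end{equation}

Let $H\subset\A$ be the span of $v_1,\dots,v_N$, let $\pi$ be the orthogonal projection onto $H$, and put $h=\db^*\Box^{-1}(1-\pi)$. Then
\[
1-\pi=\db h+h\db,\qquad h^2=h\pi=\pi h=0,\qquad h\db h=h.
\]
On every $W_s$, the operator $h$ has norm at most $\epsilon$ and $\db h$ is an orthogonal projection. Also $h$ maps $W_s$ continuously to $W_{s+1}$.

\subsection{Gauge fixing}
The form $\alpha$ is not small. The following lemma uses instead the smallness of $h$.

\begin{lemma}\label{gauge}
Let $\alpha$ be flat with $\|\alpha\|_{s_1}\leq r$. Then $M(V,\alpha)$ is isomorphic to $M(V,\beta)$, where $\beta$ is smooth and flat, and
\[
\|\beta\|_{s_1}\leq2r,\qquad\beta=\pi\beta-h(\beta^2).
\]
\end{lemma}
\begin{proof}
On the elements $z$ of degree one with $\|z\|_{s_1}\leq2r$, consider the map
\[
z\longmapsto\alpha+(hz)\alpha-\big((1-\db h)z\big)(hz).
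\]
Its values have norm at most $r(1+6\epsilon r)\leq2r$, and its Lipschitz constant is at most $5\epsilon r<1$. Let $z$ be its fixed point, and put
\[
u=hz,\qquad\beta=(1-\db h)z,\qquad g=1+u.
\]
Then $\|\beta\|_{s_1}\leq2r$ and $h\beta=0$. Since $\|u\|_{s_1}\leq2\epsilon r<1$, the element $g$ is invertible. The fixed point equation says $\beta+\db u=\alpha+u\alpha-\beta u$, that is,
\[
\db g+\beta g-g\alpha=0.
\]
Applying $\db$ gives $(\db\beta+\beta^2)g=g(\db\alpha+\alpha^2)=0$. So $\beta$ is flat, and $\beta=\pi\beta+h\db\beta=\pi\beta-h(\beta^2)$.

As $h$ gains one derivative, the last equation shows that $\beta$ is smooth. Then $u=h(\alpha+u\alpha-\beta u)$ shows that $u$ is smooth. Thus $g$ is the required isomorphism.
\end{proof}

\subsection{The structure equations}
Put $d_j=1-\deg v_j$. An element of degree one of $H\otimes\End V$ is a sum $a=\sum_{j=1}^Nv_j\otimes a_j$ with $a_j\in\End^{d_j}V$. We identify it with the tuple $(a_j)$. Define
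\[
\Psi_1(a)=a,\qquad\Psi_k(a)=-h\sum_{j=1}^{k-1}\Psi_j(a)\Psi_{k-j}(a),\qquad\Psi(a)=\sum_{k\geq1}\Psi_k(a),
\]
and define $\Phi$ and its components $\Phi_j$ by
\begin{equation}\label{Phi}
\Phi(a)=\db a+\pi\big(\Psi(a)^2\big)=\sum_{j=1}^Nv_j\otimes\Phi_j(a).
\end{equation}
The Koszul signs in these formulas depend only on the degrees of the $v_j$. So each $\Phi_j$ is a power series in $N$ noncommuting variables, with scalar coefficients independent of $V$.

\begin{lemma}\label{series}
The coefficients of the $\Phi_j$ are absolutely summable, even when a word of length $k$ is weighted by $2^k$. Suppose $\|a_j\|\leq2$ for all $j$. Then:
\begin{enumerate}
\item $\alpha=\Psi(a)$ converges, is smooth, and is the unique solution of degree one of $\alpha=a-h(\alpha^2)$ with $\|\alpha\|_{s_0}\leq4R$;
\item $\alpha$ is flat if and only if $\Phi(a)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\|a\|_{s_0}\leq2R$. By induction, $\|\Psi_k(a)\|_{s_0}\leq\mathrm{Cat}_{k-1}\epsilon^{k-1}(2R)^k$, where $\mathrm{Cat}_k\leq4^k$ are the Catalan numbers. By \eqref{eps}, the sum of these bounds is
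\[
\frac{1-\sqrt{1-8\epsilon R}}{2\epsilon}\leq4R.
\]
The same recursion bounds the weighted sum of the norms of the coefficients of all words in $\Psi$. This gives the first assertion.

The series solves $\alpha=a-h(\alpha^2)$. The solution is unique because $\alpha\mapsto h(\alpha^2)$ has Lipschitz constant at most $8\epsilon R\le1/2$ on the ball. It is smooth because $h$ gains one derivative.

Put $\Theta=\db\alpha+\alpha^2$. Since $\db(\alpha^2)=\Theta\alpha-\alpha\Theta$, we find
\[
\Theta=\db a-\db h(\alpha^2)+\alpha^2=\Phi(a)+h(\Theta\alpha-\alpha\Theta).
\]
The last term has norm at most $\frac12\|\Theta\|_{s_0}$. So $\Theta=0$ if and only if $\Phi(a)=0$.
\end{proof}

\begin{proposition}\label{dense}
For every Hermitian cohesive module $E$ there is a solution $(V,a)$ of \eqref{main} with $M(V,\Psi(a))\cong E\oplus E[1]$ and $\dim V\leq C\,\En(E)$.
\end{proposition}
\begin{proof}
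Take $M(V,\alpha)$ from Corollary \ref{models} and $\beta$ from Lemma \ref{gauge}. Write $\beta=\sum_{j\geq1}v_j\otimes\beta_j$. By \eqref{coef} and the definition of $v_j$, we have $\|\beta_j\|\leq2/3$ for all $j$. In particular $\|\beta\|_{s_0}\leq R$. Put $a=\pi\beta$, so that $a_j=\beta_j$ for $j\le N$. Lemma \ref{series} gives $\beta=\Psi(a)$ and $\Phi(a)=0$.
\end{proof}

\subsection{Twisted complexes}
Consider the dg-category whose objects are the spaces $V$ and whose morphism complexes are $\A\otimes\Hom(V,V')$. We regard it as an $A_\infty$-category in the suspended sign convention, with operations $\db$ and $x\cdot y=(-1)^{|x|+1}xy$.

The homotopy transfer theorem \cite{Mer,KS} gives an $A_\infty$-category with the same objects and with morphism spaces $H\otimes\Hom(V,V')$, together with an $A_\infty$-functor $\psi$ from it to the dg-category. Here $\psi_1$ is the inclusion, $m_1=\db$, and for $l\geq2$,
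\[
\psi_l=-h\sum_{j=1}^{l-1}\psi_j\cdot\psi_{l-j},\qquad m_l=\pi\sum_{j=1}^{l-1}\psi_j\cdot\psi_{l-j}.
\]
On elements of degree one, $\sum_l\psi_l(a,\dots,a)=\Psi(a)$ and $\sum_lm_l(a,\dots,a)=\Phi(a)$. For the norm $\|\cdot\|_{s_0}$ we have, as above,
\begin{equation}\label{ml}
\|\psi_l\|\leq(4\epsilon)^{l-1},\qquad\|m_l\|\leq4(4\epsilon)^{l-2}\quad(l\geq2).
\end{equation}

\begin{definition}
The objects of $\Tw(X)$ are the solutions $(V,a)$ of \eqref{main}. The morphisms from $(V,a)$ to $(V',a')$ are $H\otimes\Hom(V,V')$. For morphisms $f_i$ from $(V^{(i-1)},a^{(i-1)})$ to $(V^{(i)},a^{(i)})$, we set
\[
m_k^{\mathrm{tw}}(f_k,\dots,f_1)=\sum m_l\big(a^{(k)},\dots,a^{(k)},f_k,a^{(k-1)},\dots,f_1,a^{(0)},\dots,a^{(0)}\big),
\]
summed over all ways of inserting the $a^{(i)}$. We define $\psi_k^{\mathrm{tw}}$ from $\psi_l$ in the same way.
\end{definition}

\begin{proof}[Proof of Theorem \ref{T2}]
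There are $\binom lk$ terms with $l$ arguments, and each inserted element has norm at most $R$. Since $4\epsilon R\leq1/4$, the bounds \eqref{ml} show that these series converge absolutely. So do the double series obtained by substituting one into another. We may therefore sum the identities satisfied by $m_l$ and $\psi_l$ over all insertions and rearrange, as for ordinary twisted complexes.

Using $\Phi(a)=0$, we conclude that $\Tw(X)$ is an $A_\infty$-category. Likewise $\psi^{\mathrm{tw}}$ is an $A_\infty$-functor to the dg-category of cohesive modules, sending $(V,a)$ to $M(V,\Psi(a))$. Its values are smooth forms: by the recursion for $\psi_l$, each value $x$ satisfies an equation $x=x'-h\delta x$, with $\delta$ as below and $x'$ smooth by induction on $k$.

\emph{The functor is fully faithful on cohomology.} Put $\alpha=\Psi(a)$, $\alpha'=\Psi(a')$ and $\delta x=\alpha'x-(-1)^{|x|}x\alpha$. The morphism complex from $M(V,\alpha)$ to $M(V',\alpha')$ is $\A\otimes\Hom(V,V')$ with differential $\db+\delta$. We have $\|h\delta\|\leq8\epsilon R\leq1/2$. So $1+h\delta$ is invertible on $W_{s_0}\otimes\Hom(V,V')$, and also on smooth forms since $h$ gains one derivative. The recursions give
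\[
\psi_1^{\mathrm{tw}}=(1+h\delta)^{-1},\qquad m_1^{\mathrm{tw}}=\db+\pi\delta(1+h\delta)^{-1}
\]
on $H\otimes\Hom(V,V')$. By Lemma \ref{HPL}, $\psi_1^{\mathrm{tw}}$ is a quasi-isomorphism.

\emph{The essential image is triangulated.} The same matrices acting on $V\otimes\mathbb C[\pm1]$ represent the shifts. By full faithfulness, every class in $\operatorname{Ext}^1(M(V,\alpha),M(V',\alpha'))$ is represented by $\psi_1^{\mathrm{tw}}f$ for a cocycle $f$ of degree one. For small $\tau>0$, the element
\[
c=\begin{pmatrix}a'&\tau f\\0&a\end{pmatrix}\in H\otimes\End(V'\oplus V)
\]
has $\|c_j\|<1$ for all $j$. It satisfies
\[
\Phi(c)=\begin{pmatrix}0&\tau m_1^{\mathrm{tw}}f\\0&0\end{pmatrix}=0,\qquad\Psi(c)=\begin{pmatrix}\alpha'&\tau\psi_1^{\mathrm{tw}}f\\0&\alpha\end{pmatrix}.
\]
The middle term of an extension does not change when its class is multiplied by $\tau$. So it is represented by $(V'\oplus V,c)$.

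By Proposition \ref{dense}, the essential image contains every $\sF\oplus\sF[1]$. The category $D(X)$ has a bounded t-structure and hence is idempotent complete. This proves the last assertion.
\end{proof}

\begin{remark}
The $A_\infty$-algebra $H$ is quasi-isomorphic to the Dolbeault algebra, and so to $\mathbb C$ when $X$ is a projective space. The information lies in the domain of convergence. Strictly upper triangular solutions of \eqref{main} give only iterated extensions of shifts of $\mathcal O_X$.
\end{remark}

\section{Mass and energy}
\subsection{Basic properties of the mass}
Recall that $\mass(\sF)$ is the least $\dim V$ such that $\sF$ is a direct summand of $M(V,\Psi(a))$ for a solution of \eqref{main}. It is finite by Theorem \ref{T2}. It plays the role of the complexity relative to a generator, introduced in \cite{DHKK}, on manifolds where no generator need exist.

\begin{proof}[Proof of Theorem \ref{T3}, parts 1--4]
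1. Only the triangle inequality needs proof. Choose $\sG'$ and $\sG''$ such that $\sF'\oplus\sG'$ and $\sF''\oplus\sG''$ are represented by solutions of sizes $\mass(\sF')$ and $\mass(\sF'')$. Then $\sF\oplus\sG'\oplus\sG''$ is an extension of these two objects. The proof of Theorem \ref{T2} represents it on the direct sum of the two spaces.

2. The morphisms of all degrees between two solutions are the cohomology of a complex of dimension $N\dim V\dim V'$.

3. The first inequality follows from Proposition \ref{dense}. For the second, Lemmas \ref{norms} and \ref{series} bound $\|\Psi(a)\|_{C^1}$ uniformly over all solutions, and \eqref{triv} applies.

4. The object $\sF$ is a direct summand of a Hermitian cohesive module $E$ with $\En(E)\leq C\mass(\sF)$. The object $\sK$ is a direct summand of some $M(U,\kappa)$ with $\dim U=\mass(\sK)$ and $\|\kappa\|_{C^1}$ uniformly bounded. By Proposition \ref{image} and Lemma \ref{count}, $\mathsf{FM}_{\sK}\sF$ is a direct summand of some $M(V,\alpha)$ with
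\[
\|\alpha\|_{C^1}\leq C,\qquad\dim V=\dim U\cdot N_E(\lambda)\leq C\,\mass(\sK)\,\mass(\sF).
\]
Now apply \eqref{triv} and part 3 on $Y$.
\end{proof}

By part 3, the mass is independent of the choices of section 3 up to a constant factor. By part 4, it is preserved up to a constant factor by Fourier--Mukai equivalences whose inverses are Fourier--Mukai transforms.

\subsection{Bounded families}
\begin{definition}\label{bdd}
A set of objects of $D(X)$ is \emph{bounded} if there are finitely many complex manifolds $S_i$, compact subsets $S_i'\subset S_i$ and cohesive modules $E_i$ on $X\times S_i$, such that each object of the set is a direct summand of $E_i|_{X\times\{t\}}$ for some $i$ and some $t\in S_i'$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{T3}, part 5]
Suppose the set is bounded, and choose metrics on the $E_i$. The energy of the fiber over $t$ is continuous in $t$, so it is bounded on $S'_i$. By part 3 the masses are bounded. The degrees of the cohomology sheaves are clearly bounded.

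Conversely, suppose that $\mass(\sF)\leq m$ and that $\sF$ has cohomology in degrees $[-d,d]$. Take a solution $(V,a)$ with $\dim V\leq m$ having $\sF$ as a direct summand. Since $d_j\in[1-n,1]$, the solution splits as a direct sum wherever $n$ consecutive degrees are missing from $V$. So it is a sum of solutions, each occupying an interval of degrees of length at most $mn$.

If a summand $T$ has all its cohomology above degree $d$, or all of it below degree $-d$, then every composite $\sF\to T\to\sF$ vanishes, and $T$ can be discarded. We may therefore assume that $V$ lies in degrees of absolute value at most $d+mn+n$. This leaves finitely many graded spaces $V$.

For each of them, the equations $\Phi(a)=0$ define a closed analytic subset of the open set $\{\|a_j\|<2\}$. Let $S$ be a resolution of singularities of this subset with its reduced structure. Let $S'\subset S$ be the preimage of $\{\|a_j\|\leq1\}$, which is compact.

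The form $\alpha=\Psi(a)$ depends holomorphically on the point of $S$, with values in $W_{s_0}\otimes\End V$. The equation $\alpha=a-h(\alpha^2)$ shows that the same holds in every $W_s\otimes\End V$. By Lemma \ref{series}, $\db_X+\db_S+\alpha$ is a flat superconnection on $X\times S$. This is the required family.
\end{proof}

\subsection{Comparison with the Harder--Narasimhan mass}
Let $\sigma$ be a stability condition on $D(X)$ with central charge $Z_\sigma$. The mass $m_\sigma(\sF)$ is the sum of $|Z_\sigma|$ over the Harder--Narasimhan factors of $\sF$. It is invariant under shifts, additive on direct sums, and subadditive on exact triangles \cite{Ike}.

Following Halpern-Leistner and Robotis \cite{HLR}, we say that $\sigma$ has a \emph{mass--Hom bound} if for every $\sG$ there is a constant $C_{\sG}$ such that
\begin{equation}\label{MH}
\sum_i\dim\Hom(\sG,\sF[i])\leq C_{\sG}\,m_\sigma(\sF)\qquad\text{for all }\sF.
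\end{equation}
This holds on the component of the space of stability conditions that contains Li's; see \cite[Thm.~7.5]{LLL} and \cite[\S1.5.2]{KSY}.

\begin{proof}[Proof of Theorem \ref{T4}]
We use the standard argument with the diagonal \cite{BV}. Resolve $\mathcal O_\Delta$ on the left by finite sums of line bundles $\mathcal O(-k)\boxtimes\mathcal O(-k)$. Extension groups of coherent sheaves on $X\times X$ vanish above degree $2n$, so $\mathcal O_\Delta$ is a direct summand of a sufficiently long brutal truncation of the resolution. Hence there is a fixed finite list $k_1,\dots,k_t$ such that every $\sF$ is a direct summand of an iterated extension of shifts of the objects
\[
\mathcal O(-k_i)\otimes R\Gamma(X,\sF(-k_i)),\qquad i=1,\dots,t.
\]
Both $\mu=\mass$ and $\mu=m_\sigma$ are shift invariant, subadditive and monotone on direct summands. Both therefore satisfy
\[
\mu(\sF)\leq\sum_i\mu(\mathcal O(-k_i))\dim H^\bullet(X,\sF(-k_i)).
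\]
The dimensions on the right are at most $Cm_\sigma(\sF)$ by \eqref{MH}, and at most $C\mass(\sF)$ by part 2 of Theorem \ref{T3}. So $\mass$ and $m_\sigma$ are comparable, and part 3 of Theorem \ref{T3} completes the proof.
\end{proof}

\begin{corollary}
Under the hypotheses of Theorem \ref{T4}, every $\sigma$-semistable object $\sF$ is a direct summand of the object defined by a solution of \eqref{main} with $\dim V\leq C|Z_\sigma(\sF)|$. The constant does not depend on the class or the phase of $\sF$.
\end{corollary}

\end{document}
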